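\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,textwidth=15cm,textheight=24cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{main}{Main Theorem}
\newtheorem{icor}{Corollary}
\newtheorem{ithm}[icor]{Theorem}
\renewcommand{\theicor}{\Alph{icor}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bt}{\beta_1^{(2)}}
\newcommand{\m}{^{-1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Measured splittings and actions on $\R$-trees.}
\author{Claude}
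\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finitely presented group whose first $\ell^2$-Betti number vanishes.
We show that if the orbit relation of a free probability measure preserving action of $G$
splits into non-amenable pieces over a malnormal amenable subrelation, then $G$ itself acts
non-trivially on an $\R$-tree with amenable arc stabilizers. Combined with Rips theory, this
transports splittings through measure equivalence.

When $G$ is hyperbolic, its JSJ decomposition controls all splittings of its orbit relations
over amenable subrelations, and the JSJ tree is an invariant of measure equivalence.
The $\R$-tree is obtained by superposing infinitely many independent copies of the measured splitting.
\end{abstract}

Rips theory converts actions on $\R$-trees into splittings, under stability hypotheses
(\cite{BF,Gui}; see \cite{Min} for what happens without them).
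To apply it, one needs a way of producing such actions from weaker information about a group.
For instance, $\R$-trees are one step in Bowditch's proof that the JSJ decomposition of a one-ended
hyperbolic group can be read from its boundary, and is therefore invariant under
quasi-isometry (\cite{Bowditch}; see \cite{Pap} for finitely presented groups).

We address the analogous problem for \emph{measure equivalence}. Two countable groups are measure equivalent if
they have commuting measure preserving actions on a standard measure space, each with a fundamental domain of finite measure.
If one of them acts on a simplicial tree, the other one inherits a \emph{measured tree}:
a family of trees $T_x$ indexed by a probability space $X$ on which it acts, with isomorphisms $g:T_x\to T_{gx}$.
Measured trees are also the Bass--Serre trees of the decompositions of orbit relations as amalgams.
The question is whether a group having a measured tree acts on an actual tree.

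A Kazhdan group has no non-trivial measured tree \cite{AS}.
The Bass--Serre rigidity theorems of \cite{IPP,CH,Sako,AG} compare two decompositions which are given in advance.
Kida \cite{Kida} shows that groups measure equivalent to certain amalgams do split, and
Guirardel--Horbez \cite{GH} use canonical splittings of groupoids to study $\mathrm{Out}(F_N)$.
In Kida's work, the vertex groups are assumed to have a rigidity property, such as property (T), which forces them to fix
a vertex in measured trees.

Without any hypothesis, the answer is negative. A hyperbolic triangle group fixes a point in every $\R$-tree,
and it is commensurable with a surface group. Our main result says that this cannot happen
when the first $\ell^2$-Betti number $\bt$ vanishes. It concerns \emph{malnormal measured splittings}
(Definition \ref{dfn_mal}). These are modelled on amalgams of non-amenable groups over an almost malnormal amenable subgroup.

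\begin{main}
Let $G$ be a finitely presented group with $\bt(G)=0$, having a malnormal measured splitting $T$.
Let $H_1,\dots,H_p$ be finitely generated subgroups which are elliptic in $T$.

Then $G$ has a non-trivial isometric action on an $\R$-tree with amenable arc stabilizers, in which each $H_i$ fixes a point.

If $G$ is only finitely generated, it still has a non-trivial isometric action on an $\R$-tree.
\end{main}

No negative curvature is assumed on $G$, and no integrability is assumed on $T$.
Guirardel's theorem \cite{Gui} then gives splittings.

\begin{icor}\label{cor_split}
In Main Theorem, assume that $G$ is finitely presented and that its amenable subgroups are finitely generated.
Then $G$ splits over an amenable subgroup relative to $H_1,\dots,H_p$.
\end{icor}

\begin{icor}\label{cor_me}
Let $A,B$ be countable non-amenable groups with $\bt(A)=\bt(B)=0$, and let $C$ be an infinite amenable group,
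almost malnormal in both. Let $G$ be a finitely generated group measure equivalent to $A*_CB$.

Then $G$ acts non-trivially on an $\R$-tree. If $G$ is finitely presented, arc stabilizers can be taken amenable.
If moreover its amenable subgroups are finitely generated, then $G$ splits over an amenable subgroup.
\end{icor}

For hyperbolic groups, malnormality can be dropped, and we get a precise description.

\begin{ithm}\label{thm_hyp}
Let $G$ be a non-elementary hyperbolic group with $\bt(G)=0$, and let $J$ be its JSJ tree.
Then every non-elementary vertex stabilizer of $J$ is elliptic in every measured tree with amenable edges.

In particular, $G$ has a non-trivial measured tree with amenable edges if and only if it splits over a two-ended subgroup.
\end{ithm}

\begin{ithm}\label{thm_jsj}
Let $G$ and $J$ be as above, and let $H$ be any countable group measure equivalent to $G$.
Then $H$ acts minimally on $J$, and each vertex or edge stabilizer of $H$ is measure equivalent to a stabilizer of the same type in $G$.

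If $H$ is hyperbolic, the JSJ trees of $G$ and $H$ are isomorphic, by an isomorphism under which corresponding stabilizers are measure equivalent.
\end{ithm}

The idea of the proof is to compare $T_x$ with $T_y$ for independent points $x,y\in X$.
In a surface, two random systems of lines may cross. We first show that $\bt(G)=0$ forbids this:
the edges of $T_x$ are elliptic in $T_y$. This rests on a dimension count (Theorem \ref{thm_proper}).

We then superpose infinitely many independent copies. Each edge cuts the superposition into \emph{branches}.
By the Hewitt--Savage law, a branch can be viewed as a subset of a fixed measure space.
The main difficulty is that branches need not be nested, because a piece attached along a small subrelation
may slide from one edge to another. However, when two branches fail to be nested, they produce a third one
which occurs in the copies as often as the first two together. So the most frequent branches are nested.
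They define a non-nesting action on a real tree, and a theorem of Levitt makes it isometric.

Section \ref{sec_prelim} fixes the vocabulary and states the results we quote.
Section \ref{sec_proper} contains the dimension count, and Section \ref{sec_ell} deduces ellipticity.
Branches are studied in Section \ref{sec_branch}.
Main Theorem and its corollaries are proved in Section \ref{sec_main}, and Theorems \ref{thm_hyp} and \ref{thm_jsj} in Section \ref{sec_hyp}.
Section \ref{sec_ex} gives examples. The appendix proves a known fact about hyperbolic groups in the form we need.

\section{Preliminaries}\label{sec_prelim}

\subsection{Bundles}

Let $G$ be a countable group acting freely on a standard probability space $(X,\mu)$, preserving $\mu$.
All sets and maps are Borel, and all statements are meant to hold over a conull subset of $X$.

A \emph{bundle} is a standard Borel $G$-space $Y$ with a countable-to-one equivariant map to $X$.
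Its fibres are denoted by $Y_x$. Integrating their counting measures gives an invariant measure, still denoted by $\mu$.
Maps between bundles are fibrewise. A pair $(y,y')$ always means a point of the fibre product.
A bundle should be thought of as a $G$-set. The basic example is $X\times G/H$, and the next definitions
correspond to $H$ being finite, infinite, or amenable.

A bundle has a largest invariant subset admitting a fundamental domain. Its points are called \emph{proper},
and the other points are \emph{recurrent}.
A bundle is proper if and only if it maps equivariantly to the non-empty finite subsets of $G$.
A Borel set meets a recurrent orbit in an empty or infinite set.
A recurrent bundle has subsets of arbitrarily small measure which meet every orbit.

A bundle $Y$ is \emph{amenable} if there are maps $m_n:Y\to\Prob(G)$ such that $\|m_n(gy)-gm_n(y)\|_1\to0$ for all $g$ and $y$.
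Equivalently, its orbit relation is hyperfinite \cite{CFW}.
The points of the largest amenable invariant subset of a bundle are called \emph{amenable}. Proper points are amenable.
These notions are unchanged when $X$ is replaced by its product with another probability measure preserving action.
We shall constantly use the following facts.
\begin{enumerate}
\item If one attaches equivariantly to $y$ a non-empty finite set of proper (resp.\ amenable) points of some bundle,
then $y$ is proper (resp.\ amenable). In particular, equivariant maps send recurrent points to recurrent points.
\item If one attaches equivariantly to $y$ one or two sequences of proper points, each defined up to a shift and finitely many terms,
then $y$ is amenable. Indeed, proper points map equivariantly to $G$, and one takes Ces\`aro means.
\item Let $\Lambda\subset G$ be a subgroup. Suppose that a non-null $\Lambda$-invariant subset of $X$ maps $\Lambda$-equivariantly
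to non-empty finite sets of amenable points. Then $\Lambda$ is amenable.
\end{enumerate}

\subsection{Measured trees}

A \emph{measured tree} $T$ consists of two bundles $V$ and $E$, with equivariant origin and terminus maps $E\to V$
which make each fibre $T_x$ a tree. A \emph{half-tree} is the vertex set of one of the two components of the complement of an open edge.
The \emph{directions} at a vertex $z$ are the half-trees adjacent to $z$ which do not contain it.

A bundle is \emph{elliptic} in $T$ if it maps equivariantly to $V$.
A subgroup $H\subset G$ is \emph{elliptic} if there is an $H$-equivariant section $X\to V$.
We say that $T$ is \emph{non-trivial} if no non-null invariant subset of $X$ is elliptic.

\begin{lem}[compare \cite{AS}]\label{lem_ends}
An amenable bundle is the union of two invariant subsets, one which is elliptic in $T$,
and one which maps equivariantly to sets of one or two ends of $T$.
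\end{lem}

\begin{proof}
Choose a section $o:X\to V$, and push $m_n(y)$ to $T_x$ by $g\mapsto g\,o(g\m x)$.
Taking a weak-$*$ limit of the masses of half-trees, we attach equivariantly to $y$ a finitely additive probability on half-trees.
The edges having mass $1/2$ on both sides form a segment, a ray, a line, or the empty set.
The first three cases give a vertex or two ends. In the last case, orient each edge towards its heavier side.
The edges then point to a vertex or to an end.
\end{proof}

\begin{dfn}\label{dfn_mal}
A \emph{malnormal measured splitting} of $G$ is a measured tree, whose fibres are not points,
with an invariant bipartition $V=V_0\sqcup V_1$ such that:
\begin{enumerate}
\item the vertices in $V_0$, called \emph{walls}, are amenable and have valence at least $2$;
\item two distinct walls form a proper pair;
\item no vertex in $V_1$ is amenable.
\end{enumerate}
\end{dfn}

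Its existence forces $G$ to be non-amenable. Its edges are amenable, and its segments of length $3$ are proper.
Hence, if one or two ends of $T$ are attached equivariantly to $y$, then $y$ is amenable and $(y,z)$ is proper for every vertex $z$.

\begin{lem}\label{lem_half}
Let $\cD$ be an invariant set of half-trees in a malnormal measured splitting.
If $\cD_x\neq\emptyset$, then every half-tree of $T_x$ contains an element of $\cD_x$.
\end{lem}

\begin{proof}
A set of directions attached equivariantly to $v\in V_1$ is empty or infinite, since $v$ is not amenable.
Every half-tree meets $V_1$. So the intersection of all elements of $\cD_x$ is empty:
otherwise a vertex of $V_1$ outside it would have a preferred direction.
Thus each $v\in V_1$ has a direction containing an element of $\cD_x$, hence infinitely many such directions.
A half-tree containing $v$ contains all of them but one.
\end{proof}

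\subsection{Couplings}\label{sec_coupling}

Let $\Sigma$ be a measure equivalence coupling of $G$ and $G'$. Taking a product with Bernoulli shifts, we may assume that $G\times G'$ acts freely.
If $G'$ acts on a countable tree $J'$ without inversion, then $(\Sigma\times J')/G'$ is a measured tree for $G$ over $X=\Sigma/G'$.
We call it the \emph{induced} tree.

For $K\subset G'$, the actions of $G$ on $\Sigma/K$ and of $K$ on $\Sigma/G$ are stably orbit equivalent.
So the bundle $\Sigma/K$ is proper if $K$ is finite, and recurrent otherwise.
It is amenable if $K$ is amenable, and has no amenable point otherwise.
Recall that the vanishing of $\bt$ is invariant under measure equivalence \cite{Gab}.
Recall also that if a group is a finite graph of groups with infinite amenable edge groups,
then its $\bt$ is the sum of those of the vertex groups \cite{CG}.

\subsection{Two theorems on $\R$-trees}

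An action on an $\R$-tree is \emph{non-trivial} if it has no global fixed point.
An action by homeomorphisms is \emph{non-nesting} if no element maps an arc properly into itself.
In such an action, an element without fixed point translates along a line \cite{Lev}.

\begin{thm}[Levitt {\cite[Theorem 1]{Lev}}]\label{thm_levitt}
Consider a non-trivial non-nesting action of a finitely presented group on an $\R$-tree $\mathbb T$,
and finitely many finitely generated subgroups, each fixing a point.
Then the group has a non-trivial isometric action on an $\R$-tree $\mathbb T_0$ in which each of these subgroups fixes a point,
and such that a subgroup fixing an arc of $\mathbb T_0$ fixes an arc of $\mathbb T$.
\end{thm}

\begin{thm}[Guirardel {\cite[Theorem 5.1, Corollary 5.2]{Gui}}]\label{thm_gui}
Consider a minimal non-trivial isometric action of a finitely generated group on an $\R$-tree which is not a line,
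and subgroups $H_1,\dots,H_p$, each fixing a point.
Assume that arc stabilizers are finitely generated, and that increasing sequences of arc stabilizers are stationary.
Then the group splits relative to the $H_i$ over an extension of a cyclic group by a group fixing an arc.
\end{thm}

\section{The proper edge lemma}\label{sec_proper}

Alvarez and Gaboriau \cite{AG} proved that a nowhere amenable relation with $\bt=0$ is freely indecomposable.
We need a version of this for the vertex bundles of a measured tree, which may have infinite measure.
We work modulo subspaces of small dimension, in the spirit of \cite{PT}.

An \emph{invariant subspace} is a measurable field of closed subspaces $W_x\subset\ell^2G$ with $W_{gx}=gW_x$.
Its von Neumann dimension is $\dim W=\int\|P_{W_x}\delta_1\|^2d\mu$.
The dimension is monotone and countably subadditive.
Moreover, if one vector is attached to each point of a subset $D$ of a bundle,
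then the invariant subspace generated by these vectors has dimension at most $\mu(D)$.

A \emph{cocycle} on a bundle $Y$ is a map $b:G\times Y\to\ell^2G$ with $b(gh,y)=b(g,hy)+g\,b(h,y)$.
It is \emph{trivial modulo $W$} if there is $\xi:Y\to\ell^2G$ such that $b(g,y)\equiv\xi(gy)-g\xi(y)$ modulo $W_{gx}$ for all $y\in Y_x$.

\begin{dfn}
A bundle is \emph{acyclic} if every cocycle on it is trivial modulo invariant subspaces of arbitrarily small dimension.
\end{dfn}

Invariant subsets of acyclic bundles are acyclic.

\begin{lem}\label{lem_acyclic}
\begin{enumerate}
\item An amenable recurrent bundle is acyclic.
\item If $G$ is finitely generated, non-amenable, and $\bt(G)=0$, then $X$ is acyclic.
\item If $X$ and the edge bundle $E$ of a measured tree are acyclic, so is its vertex bundle $V$.
\end{enumerate}
\end{lem}

\begin{proof}
For 1, take a set $D$ of measure less than $\eps$ meeting every orbit.
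By hyperfiniteness, the orbit relation on $D$ is generated by one transformation $y\mapsto g(y)y$.
Let $W$ be generated by the vectors $b(g(y),y)$, $y\in D$. Then $\dim W<\eps$, and $b(g,y)\in W$ whenever $y$ and $gy$ lie in $D$.
So the formula $\xi(gy)=b(g,y)$, $y\in D$, is consistent modulo $W$, and it trivializes $b$.

For 2, let $W$ be generated by those vectors $b(s,x)$ whose norm exceeds $R$, where $s$ runs over a finite generating set.
Its dimension is small when $R$ is large. The projection of $b$ to $W^\perp$ is bounded on generators.
It thus defines a cocycle of $G$ in $L^2(X,\ell^2G)$, which is a multiple of the regular representation.
Under our hypotheses such a cocycle is a coboundary: this holds in each copy of $\ell^2G$ by \cite{BV},
and the spectral gap makes the resulting vectors square summable.

For 3, let $b$ be a cocycle on $V$. For an edge $e$ from $v$ to $w$, the difference $b(g,w)-b(g,v)$ is a cocycle on $E$.
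Write it as $\xi(ge)-g\xi(e)$ modulo a small subspace $W$.
Let $\xi(v,w)$ be the signed sum of $\xi$ along an arbitrary segment $[v,w]$, and choose a section $o:X\to V$. Modulo $W$,
\[
b(g,v)\equiv c(g,x)+\xi(o(gx),gv)-g\,\xi(o(x),v),\quad\text{where } c(g,x)=b(g,o(x))+\xi(g\,o(x),o(gx)).
\]
So the projection of $c$ to $W^\perp$ is a cocycle on $X$, and trivializing it trivializes $b$.
\end{proof}

Let $Y$ be a bundle, $T$ a measured tree, and $D$ a set of pairs $(y,z)\in Y\times_XV$ of finite measure.
A \emph{mark} of $y$ at the vertex $z$ is an element $g\in G$ such that $(gy,gz)\in D$.
An edge is \emph{essential} for $y$ if each of its two sides carries infinitely many marks of $y$.

\begin{thm}[Proper edge lemma]\label{thm_proper}
Assume that $Y$ is acyclic. Let $y\in Y$ have an essential edge $e$ such that $(y,e)$ is proper.
Then $y$ is amenable, and $(y,z)$ is proper for every vertex $z$.
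\end{thm}

\begin{proof}
The proper essential pairs are covered by countably many sets $Q=G\cdot Q_0$, where $Q_0$ injects into $X$ and has disjoint translates.
Fix one of them, and restrict $Y$ to the points $y$ occurring in $Q$.
For $q\in gQ_0$, put $\delta_q=\delta_g$. These vectors span an invariant subspace of dimension $\mu(Q_0)$.

For each $y$, remove from $T$ the open edges $e$ with $(y,e)\in Q$. The components form a bundle, whose points we call pieces.
Let $N$ be a fundamental domain for the proper pieces.
The integral over $N$ of the number of marks is at most $\mu(D)$, so a proper piece carries finitely many marks.
As the removed edges are essential, a proper piece is adjacent to at least two of them.
Counting incidences gives $\mu(N)\le\mu(Q_0)$, with equality only if every piece is proper and adjacent to exactly two removed edges.
In that case all pairs $(y,z)$ are proper. Moreover the removed edges are arranged in a line, so $y$ is amenable.
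It remains to prove that $\mu(Q_0)\le\mu(N)$.

Let $c_y(z,z')$ be the signed sum of the $\delta_q$ over the removed edges in $[z,z']$.
Given a section $o:X\to V$, the formula $b(g,y)=c_{gy}(g\,o(x),o(gx))$ defines a cocycle on $Y$.
Trivialize it by $\xi$ modulo $W$, with $\dim W<\eps$.
Let $f(y,z)$ be the projection of $\xi(y)+c_y(o(x),z)$ to $W^\perp$. Then $f$ is equivariant and constant on pieces.
It vanishes on recurrent pieces, because a non-zero vector of $\ell^2G$ has maximal modulus on a non-empty finite set.
Modulo $W$, each $\delta_q$ is a difference of two values of $f$. Therefore $\mu(Q_0)\le\eps+\mu(N)$.
\end{proof}

\begin{cor}\label{cor_convex}
Let $Y$ be acyclic. If $(y,z)$ and $(y,z')$ are recurrent, then $y$ forms a recurrent pair with every edge and vertex of $[z,z']$.
\end{cor}

\begin{proof}
Choose $D$ meeting every orbit of recurrent pairs. Then $z$ and $z'$ carry infinitely many marks of $y$,
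so the edges of $[z,z']$ are essential. Apply Theorem \ref{thm_proper}.
\end{proof}

\section{Getting ellipticity}\label{sec_ell}

From here to the end of Section \ref{sec_tree}, $G$ is finitely generated, non-amenable, and $\bt(G)=0$.
By Corollary \ref{cor_convex} applied to $Y=X$, an edge which separates two recurrent vertices of a measured tree is recurrent.
In a malnormal measured splitting, every edge separates two vertices of $V_1$.
So edges and walls are recurrent, and $V_1$ is acyclic by Lemma \ref{lem_acyclic}.

\begin{thm}\label{thm_ell}
Let $T$ and $T'$ be malnormal measured splittings over the same space. Then the bundle of walls of $T$ is elliptic in $T'$.
\end{thm}

\begin{proof}
Otherwise, by Lemma \ref{lem_ends}, there is a non-null invariant set $Y$ of walls of $T$ which have one or two equivariant ends in $T'$.
For $a\in Y$ and any vertex $z'$ of $T'$, the pair $(a,z')$ is proper.

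Consider the triples $(a,v,w)$ where $a\in Y$ and $v,w$ are distinct neighbours of $a$.
Choose a set of such triples of finite positive measure, stable under the exchange of $v$ and $w$.
Choose a section $o$ of the vertex bundle of $T'$, and let $D$ be the set of pairs $(v,o(x))$ coming from these triples.
This defines marks in $T'$ for the vertices of $V_1(T)$. Fix one of the chosen triples $(a,v,w)$, and an end $\eta$ attached to $a$.

We claim that all edges far enough along a ray to $\eta$ are essential for $v$.
Let $M$ be the set of vertices $g\m o(gx)$ such that $(ga,gv)$ begins a chosen triple.
It is non-empty, it depends equivariantly on the edge $av$, and each of its vertices carries a mark of $v$.
Its convex hull contains a ray to each end attached to $a$.
Indeed, projecting the other ends to the hull would attach to the recurrent edge $av$ a finite set of proper pairs $(a,z')$.
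So every half-tree containing $\eta$ carries infinitely many marks of $v$.
If all half-trees not containing $\eta$ carried finitely many, then $\eta$ would be determined by $v$, and $v$ would be amenable.
This proves the claim.

The same holds for $w$. Take an edge of $T'$ which is essential for both $v$ and $w$, and let $a'$ be its endpoint which is a wall.
Since $v$ and $w$ are not amenable, Theorem \ref{thm_proper} shows that $(v,a')$ and $(w,a')$ are recurrent.
In particular $a'$ has no equivariant set of one or two ends in $T$.
By Lemma \ref{lem_ends}, it has an equivariant vertex $z\in T$.
Now $a$ is the second vertex of $[v,z]$ or of $[w,z]$. So $(a,a')$ is recurrent, a contradiction.
\end{proof}

\section{Independent copies}\label{sec_branch}

Fix a malnormal measured splitting $T$ over $X$. In this section the base space is $\Omega=X^\N$, with the diagonal action.
For $\omega=(x_i)$, the \emph{$i$-th copy} is $T_i=T_{x_i}$.
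Let $\cW$ be the disjoint union of the sets of walls of all copies.
Two walls are \emph{transverse} if they form a proper pair. Distinct walls of one copy are transverse.

Theorem \ref{thm_ell}, applied over $X\times X$, gives an equivariant map which sends each wall of $T_x$ to a vertex of $T_y$.
Fix it once and for all, and use it for every ordered pair of distinct copies.
Each wall $b\in\cW$ now has a \emph{position} $\pi_i(b)\in T_i$ for every $i$, where $\pi_i(b)=b$ if $b\in T_i$.

\subsection{Blow-ups}

Consider measured trees $S$ over $\Omega$ endowed with two equivariant maps:
a position map $\pi_S:\cW\to V(S)$, and a map $e\mapsto a(e)$ from edges to $\cW$.
The copies are examples, $a(e)$ being the endpoint of $e$ which is a wall.
Given two such trees, define the \emph{blow-up} $S\ltimes S'$ as follows.
Take a copy $\{u\}\times S'$ for each vertex $u$ of $S$.
For each edge $e=uu'$ of $S$, join $(u,\pi_{S'}(a(e)))$ to $(u',\pi_{S'}(a(e)))$.
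This is a tree of the same kind, with position map $(\pi_S,\pi_{S'})$. It collapses onto $S$ and maps simplicially onto $S'$.

Let $\cS$ be the countable family of trees obtained from the copies by finitely many blow-ups.
Their edges are amenable. A subgroup which is elliptic in $T$ is elliptic in all of them.
For walls $b,c$ we write $[b,c]_S=[\pi_S(b),\pi_S(c)]$. The edges of this segment are recurrent, since its endpoints are.
For a half-tree $h$ of $S$, put $\cW(h)=\pi_S\m(h)$.

For points of two bundles, write $y\le y'$ if $(y,y')$ lies in the essential union of the graphs of all equivariant maps defined on invariant subsets.
This is the analogue of an inclusion of stabilizers. The relation is transitive.
If $y\le z$ and $y\le z'$, where $z,z'$ are vertices of a tree, then $y\le s$ for every vertex or edge $s$ of $[z,z']$.
If $y$ is recurrent, $y\le a$ and $y\le a'$, then $(a,a')$ is recurrent.

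\subsection{Branches}

\begin{dfn}
Let $a\in\cW$. Two walls $b,c\not\le a$ are \emph{separated by $a$ in $S$} if $[b,c]_S$ contains an edge $e\le a$.
Not being separated by $a$ in any $S\in\cS$ is an equivalence relation on the walls $b\not\le a$.
Its classes are the \emph{branches at $a$}.
\end{dfn}

Walls which are separated in $S$ or in $S'$ are separated in $S\ltimes S'$.
So finitely many separations can be achieved in a single tree, and we may require this tree to map onto any given $S\in\cS$.
There are at least two branches at $a$: each direction at $a$ in its own copy contains a wall, and the edges adjacent to $a$ are $\le a$.

\begin{lem}\label{lem_branch}
Let $a,a'\in\cW$.
\begin{enumerate}
\item A branch $P$ at $a$ which does not contain $a'$ is contained in a branch $P'$ at $a'$. If $a\notin P'$, then $P=P'$.
\item If $a$ and $a'$ have a branch in common, they are not transverse.
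\end{enumerate}
\end{lem}

\begin{proof}
Let $b,c\in P$. If $a'\not\le a$, consider only trees $S$ in which $a$ separates $b$ from $a'$.
Let $y$ be either $b$ or an edge of $[b,c]_S$, so that $y\not\le a$. We show that $y\not\le a'$.
This is clear if $a'\le a$. Otherwise, every segment from a vertex of $[b,c]_S$ to $\pi_S(a')$ contains an edge $e\le a$,
and $y\le a'$ would give $y\le e\le a$.
So $P$ lies in a branch $P'$ at $a'$. If $a\notin P'$, the reverse inclusion follows by symmetry.

For 2, we may assume that $a\not\le a'$ and $a'\not\le a$. Let $b$ belong to a common branch, which contains neither $a$ nor $a'$.
Choose $S$ such that $[b,a']_S$ contains an edge $\le a$, and $[b,a]_S$ contains an edge $\le a'$.
Let $f$ be the first edge of $[b,a']_S$ which is $\le a$ or $\le a'$, and let $z$ be its initial point.
Then $[z,\pi_S(a')]$ contains an edge $\le a$, and $[z,\pi_S(a)]$ contains an edge $\le a'$.
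So each of the relations $f\le a$ and $f\le a'$ implies the other. As $f$ is recurrent, so is $(a,a')$.
\end{proof}

\begin{lem}\label{lem_thick}
For every branch $P$, there are infinitely many $i$ such that $P$ contains $\cW(h)$ for some half-tree $h$ of $T_i$.
\end{lem}

\begin{proof}
Let $P$ be a branch at $a$. First assume that $P$ contains a wall $b\in T_i$ transverse to $a$.
Let $h$ be a direction at $b$ which does not contain $\pi_i(a)$. We claim that $\cW(h)\subset P$.
Let $c\in\cW(h)$ and $S=T_i\ltimes S'$, and let $y$ be either $c$ or an edge of $[b,c]_S$.
Then $y$ is recurrent, and $y\le z$ for some vertex $z\in h\cup\{b\}$.
If $y\le a$, then $y\le b$ because $b\in[z,\pi_i(a)]$. This contradicts transversality, and the claim follows.

Now take a half-tree $h'\subset h$ at distance at least $3$ from $\pi_i(a)$.
The walls in $\cW(h')$ are transverse to $a$, because segments of length $3$ are proper.
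By Lemma \ref{lem_half}, every half-tree of $T_x$ contains the position of a wall of an independent copy with positive probability.
So $\cW(h')$ meets infinitely many copies, and the claim applies in each of them.

It remains to see that $P$ contains a wall transverse to $a$.
Let $Z$ be the invariant set of pairs $(b,a)$ such that $b\not\le a$ and the branch of $b$ at $a$ contains no such wall.
Suppose that $(b,a)$ and $(b,a')$ lie in $Z$, where $a\neq a'$ belong to the same copy.
Then neither branch contains the other wall, so the two branches coincide by Lemma \ref{lem_branch}(1).
This contradicts Lemma \ref{lem_branch}(2).
Thus $Z$ is a countable union of graphs of equivariant maps. So $b\le a$ for all $(b,a)\in Z$, and $Z$ is empty.
\end{proof}

Two subsets of a set are \emph{nested} if one of the four intersections formed by them and their complements is empty.
Say that a branch $P$ at $a$ and a branch $P'$ at $a'$ \emph{face each other} if $a'\in P$ and $a\in P'$.
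By Lemma \ref{lem_branch}(1), branches which do not face each other are nested.
The common branches in the next lemma are reminiscent of the slices of \cite{DK}.

\begin{lem}\label{lem_face}
Let $P$ at $a$ and $P'$ at $a'$ face each other. If $a$ and $a'$ are transverse, then $P\cup P'=\cW$.
If $P$ and $P'$ are not nested, there is a set $P''$ which is a branch at every wall having $P$ or $P'$ as a branch.
\end{lem}

\begin{proof}
Let $b\notin P\cup P'$. If $b\not\le a$ or $b\not\le a'$, Lemma \ref{lem_branch}(1) shows that $b$ lies in a common branch of $a$ and $a'$.
Otherwise $b\le a$ and $b\le a'$. In both cases, $a$ and $a'$ are not transverse.

Now assume that $P$ and $P'$ are not nested. We first find a common branch $P''$ of $a$ and $a'$.
Only the case $b\le a$, $b\le a'$ remains. Then $a,a'\not\le b$.
By Lemma \ref{lem_branch}(1), a branch at $b$ which does not contain $a$ is a branch at $a$, and similarly for $a'$.
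If $a$ and $a'$ were in different branches at $b$, these would be $P'$ and $P$, which are not disjoint.
So they are in the same one, and any other branch at $b$ will do.

Let $a_1$ be any wall having $P$ as a branch. Since $P$ and $P'$ are not nested, $a_1\in P'$.
As $a\notin P''$ and $a'\notin P''$, the set $P''$ is disjoint from $P'$ and from $P$.
So $P''$ is a branch at $a'$ not containing $a_1$, and it lies in a branch at $a_1$.
This branch is not $P$, so it does not contain $a'$, and it equals $P''$. The argument for $P'$ is symmetric.
\end{proof}

\subsection{Traces and frequencies}

Everything above is invariant under finite permutations of the copies.
By the Hewitt--Savage law, a permutation invariant property of finitely many walls depends only on these walls and on the coordinates of their copies.
We apply this twice to a branch $P$, described as the branch of $b\in T_j$ at $a\in T_i$.

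First, there is a measurable subset $\bar P$ of the fixed space $V_0=V_0(T)$, depending only on $a$ and $b$,
such that for $k\neq i,j$ a wall of $T_k$ lies in $P$ if and only if it lies in $\bar P$.
We call $\bar P$ the \emph{trace} of $P$. By independence, it is determined by $P$ up to a null set.
In the same way, for a half-tree $h$ of $S\in\cS$, the set $\cW(h)$ has a trace $\bar h$.
Traces are equivariant, and they respect inclusions and Boolean operations.
Half-trees of the copies have non-null trace by Lemma \ref{lem_half}.
By Lemma \ref{lem_thick}, neither $\bar P$ nor its complement is null.

Second, the events ``some wall of $T_k$ has $P$ as a branch'', for $k\neq i,j$, are conditionally independent
given $x_i$ and $x_j$, with a common probability $w(P)$. This is the \emph{frequency} with which $P$ occurs in the copies.
Let $w^*\le1$ be the essential supremum of the frequencies of branches.
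Say that $P$ is \emph{heavy} if $w(P)>w^*/2$. If $w^*=0$, all branches are declared heavy.

\begin{prop}\label{prop_nested}
Any two heavy branches are nested.
\end{prop}

\begin{proof}
Suppose that $P,P'$ are heavy and not nested, and take $P''$ as in Lemma \ref{lem_face}.
No wall has both $P$ and $P'$ as branches, since they intersect.
By Lemma \ref{lem_branch}(2), a copy contains at most one wall having $P''$ as a branch.
So $P$ and $P'$ never occur in the same copy, and
\[ w(P'')\ge w(P)+w(P').\]
This is a contradiction if $w^*>0$.
In any case $P''$ occurs in two copies. Describing it by a wall $a$ in the first and an element $b$ outside the second,
we see that almost surely $w(P'')>0$. This is a contradiction if $w^*=0$.
\end{proof}

\section{Proof of Main Theorem and corollaries}\label{sec_main}

\subsection{A non-nesting action}\label{sec_tree}

Choose a probability measure on $V_0$ equivalent to $\mu$. The measure algebra of $V_0$ becomes a separable metric space,
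on which $G$ acts by homeomorphisms.
For a subset $U$ of it, let $\nu(U)$ be the expected number of heavy branches at walls of $T_1$ whose trace lies in $U$.
This is a non-zero invariant measure. Let $\cC$ be its support.
If $U$ is open and $\nu(U)>0$, then almost surely some heavy branch has its trace in $U$, by the Hewitt--Savage law.
Being nested is a closed condition, so Proposition \ref{prop_nested} shows that
\emph{any two elements of $\cC$ are nested}. The set $\cC$ is $G$-invariant, and it is no longer random.

\begin{lem}\label{lem_sandwich}
Let $P,P'$ be branches at transverse walls $a,a'$, with $\bar P\subset\bar P'$.
Then some $S\in\cS$ has a half-tree $h$ with $\bar P\subset\bar h\subset\bar P'$.
\end{lem}

\begin{proof}
The two branches intersect. They are distinct by Lemma \ref{lem_branch}(2).
They do not face each other, by Lemma \ref{lem_face} and because $\bar P'$ is not conull.
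So one is contained in the other. After exchanging them if their traces are equal, we have $a'\notin P$, $P\subset P'$ and $a\in P'$.
Let $P_0$ be the branch of $a'$ at $a$. It faces $P'$, so $P_0\cup P'=\cW$.
In some $S$, an edge $\le a$ separates $P$ from $P_0$. Its side $h$ containing $P$ satisfies $P\subset\cW(h)\subset P'$.
\end{proof}

\begin{lem}\label{lem_generic}
For $\nu$-almost every $K$, the stabilizer of $K$ is amenable, and each of $K$ and $K^c$ is disjoint from one of its translates.
\end{lem}

\begin{proof}
For the first assertion, let $\Lambda$ be a finitely generated subgroup whose fixed set $F$ has positive $\nu$-measure.
It suffices to show that $\Lambda$ is amenable.
Take a small ball $U\subset\cC$ with $\nu(U\cap F)>0$, centred at a set which is neither null nor conull.
Two elements of $U$ are not disjoint and do not cover $V_0$, so $U$ is totally ordered by inclusion.
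The essential intersection $K_-$ and the essential union $K_+$ of the elements of $U\cap F$ are $\Lambda$-invariant,
and $K_-$ and $K_+^c$ are not null.

Consider the walls of $T_1$ having a heavy branch with trace in $U\cap F$. This set is $\Lambda$-equivariant, and non-empty with positive probability.
If it is a singleton with positive probability, $\Lambda$ is amenable.
Otherwise, Lemma \ref{lem_sandwich} gives $S\in\cS$ which, with positive probability, has half-trees $h$ with $K_-\subset\bar h\subset K_+$.
There are only finitely many of them: each of $K_-$ and $K_+^c$ contains a non-null set of walls with the same position in $S$,
and all these half-trees separate the two positions. Since the edges of $S$ are amenable, $\Lambda$ is amenable again.

For the second assertion, let $L$ be $K$ or $K^c$. Then $L^c$ contains the trace of a branch.
By Lemma \ref{lem_thick} and independence, the set $\cD_0$ of half-trees $h$ of $T$ with $L\subset\bar h$ is not null.
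Take $h\in\cD_0$. By Lemma \ref{lem_half}, its complement contains $gh'$ for some $g\in G$ and $h'\in\cD_0$. Then $gL\cap L$ is null.
\end{proof}

Fix $K_0\in\cC$, neither null nor conull, satisfying Lemma \ref{lem_generic}.
Let $\cH$ be the countable nested family formed by the translates of $K_0$ and of its complement.

\begin{lem}\label{lem_translate}
Let $K\in\cH$ and $g\in G$ satisfy $gK\subsetneq K$. Then $\bigcap_n g^nK$ is null, and $\langle g\rangle$ is not elliptic in $T$.
\end{lem}

\begin{proof}
For $S\in\cS$ and $m\geq1$, let $F_n(\omega)$ be the set of half-trees $h$ of $S$ with $g^{n+m}K\subset\bar h\subset g^nK$.
Note that $F_{n+1}(g\omega)=gF_n(\omega)$.
We claim that $S$ and $m$ can be chosen so that these sets are non-empty with positive probability.
The claim is unchanged if $(K,g)$ is replaced by $(K^c,g\m)$, so assume $K\in\cC$.
By nestedness, all elements of a small neighbourhood $U$ of $K$ in $\cC$ lie between $gK$ and $g\m K$.
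With positive probability, a wall of $T_1$ has a branch with trace in $U$.
By Poincar\'e recurrence there is $r\ge3$ such that, with positive probability, this happens for both $U$ and $g^rU$.
One of the two traces is strictly contained in the other, so the two walls are distinct, hence transverse.
Lemma \ref{lem_sandwich} proves the claim, with $m=r+2$.

By recurrence again, there is a non-null $g$-invariant set $\Omega'$ on which $F_n\neq\emptyset$ for infinitely many positive
and infinitely many negative $n$.
If $n'>n+m$, each element of $F_{n'}$ is strictly contained in each element of $F_n$,
since the traces exclude all other relative positions of two half-trees.
A strictly decreasing sequence of half-trees has empty intersection, and a strictly increasing one exhausts the tree.
So for each vertex $z$ of $S$ over $\Omega'$, there is a largest integer $n(z)$ such that $z$ lies in an element of $F_{n(z)}$.

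If $\bigcap g^nK$ were not null, a non-null set of its walls would have the same position $z$, and $n(z)$ would not exist.
If $z(\omega)$ were a $g$-equivariant vertex of $S$, we would have $n(z(g\omega))=n(z(\omega))+1$, which is impossible on a space of finite measure.
So $\langle g\rangle$ is not elliptic in $S$, hence not in $T$.
\end{proof}

We now build the tree dual to $\cH$. Consider the functions $t:\cH\to[0,1]$ such that $t(K)+t(K^c)=1$,
and $t(K)t(L)=0$ whenever $K$ and $L$ are disjoint and not complementary.
Give positive summable lengths to the pairs $\{K,K^c\}$, and use the corresponding weighted $\ell^1$ metric.
This space is an inverse limit of finite trees under collapses of edges, and it is a compact $\R$-tree.
Its topology is that of pointwise convergence, so $G$ acts on it by homeomorphisms.
The points with $0<t(K)<1$ form an open arc, the \emph{edge} of $K$. Every arc meets an edge.
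Let $\mathbb T$ be the convex hull of the edges.

\begin{prop}\label{prop_tree}
The action of $G$ on $\mathbb T$ is non-trivial and non-nesting, with amenable arc stabilizers.
If $\langle g\rangle$ is elliptic in $T$, then $g$ fixes a point of $\mathbb T$.
\end{prop}

\begin{proof}
Edge stabilizers are amenable by Lemma \ref{lem_generic}, hence so are arc stabilizers.
A global fixed point $t$ cannot lie in an edge, as $G$ is not amenable.
So $t$ would be equal to $1$ on all translates of $K_0$, or on all translates of $K_0^c$. Lemma \ref{lem_generic} excludes this.

Suppose that $g$ maps an arc $I$ properly into itself. Replacing $g$ by $g^2$, we may assume that it preserves the orientation of $I$.
It moves an endpoint $p$ of $I$. Take an edge meeting $[p,gp]$.
It is not preserved by $g$, for it would then be fixed pointwise.
So, for the side $K$ pointing away from $p$, we have $gK\subsetneq K$, and the edges of all the $g^nK$, $n\geq0$, meet $I$.
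Since $I$ lies in a segment joining two edges, all these sets contain a common element of $\cH$.
This contradicts Lemma \ref{lem_translate}.

Finally, if $g$ has no fixed point, an edge on its axis gives $K$ with $gK\subsetneq K$, and Lemma \ref{lem_translate} applies.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Main Theorem]
Take a finite generating set of each $H_i$. These generators and their pairwise products within $H_i$ fix points of $\mathbb T$.
Apply Theorem \ref{thm_levitt} to the cyclic groups they generate.
We get a non-trivial isometric action with amenable arc stabilizers. By Serre's lemma, each $H_i$ fixes a point in it.

If $G$ is only finitely generated, write it as a direct limit of epimorphisms between finitely presented groups $G_k$.
Each $G_k$ acts on $\mathbb T$ through $G$, so it has a non-trivial isometric action on an $\R$-tree.
Having a fixed point in every isometric action on an $\R$-tree is an open property in the space of marked groups \cite{Sta}.
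So $G$ has a non-trivial action too.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_split}]
Pass to the minimal subtree. It is not a line, since $G$ is not amenable.
An increasing union of amenable subgroups is amenable, hence finitely generated.
So Theorem \ref{thm_gui} applies, and the edge group it provides is amenable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_me}]
By Section \ref{sec_coupling}, $\bt(G)=0$. Distinct edges of the Bass--Serre tree of $A*_CB$ have a finite common stabilizer.
So its barycentric subdivision induces a malnormal measured splitting of $G$, whose walls are the midpoints of edges.
\end{proof}

\section{Hyperbolic groups}\label{sec_hyp}

In this section, $G$ is a non-elementary hyperbolic group with $\bt(G)=0$. In particular it is one-ended.
Its JSJ tree $J$ (\cite{Bowditch}, see also \cite{GL2}) is a minimal bipartite tree, possibly a point, with two-ended edge stabilizers.
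Distinct vertices of $V_0(J)$ have distinct maximal two-ended stabilizers.
The stabilizers of the vertices of $V_1(J)$ are non-elementary and quasiconvex.
Each is either hanging Fuchsian or \emph{rigid}, that is, elliptic in all splittings of $G$ over virtually cyclic subgroups.
Here they all have $\bt=0$, so they are all rigid.
If $J$ is not a point, then $X\times J$ is a malnormal measured splitting.

\subsection{Trees of cylinders}

By Lemma \ref{lem_label} in the appendix, each amenable recurrent point $y$ of a bundle has a \emph{label} $\lambda(y)$,
consisting of one or two points of $\partial G$. Equivariant maps between amenable recurrent bundles preserve labels.
Conversely, a bundle which maps equivariantly to non-empty finite subsets of $\partial G$ is amenable \cite{Ad1}.
This allows us to imitate the tree of cylinders of \cite{GL1}.

\begin{lem}\label{lem_cyl}
Let $T$ be a non-trivial measured tree with amenable edges.
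Then there is a malnormal measured splitting $T_c$ such that $V_1(T_c)$ is the set of non-amenable vertices of $T$,
and there is an equivariant map $V(T)\to V(T_c)$.
\end{lem}

\begin{proof}
We first show that $T_x$ has recurrent vertices. Suppose not, so that its edges are proper.
Use the graph of a section $X\to V$ to define marks. If some edge is essential, then $x$ is amenable by Theorem \ref{thm_proper}.
Otherwise, orient each edge towards the side which carries infinitely many marks.
The edges cannot point to a vertex, as $T$ is non-trivial. So they point to an end, and $x$ is amenable again.
This is absurd because $G$ is not amenable.

By Corollary \ref{cor_convex}, the recurrent vertices span a subtree $S_x$ with recurrent edges. It is not a point.
A \emph{cylinder} is a maximal non-degenerate subtree of $S_x$ whose edges all have the same label. Cylinders are amenable.
An amenable vertex of $S_x$ has the same label as its adjacent edges in $S_x$, so it lies in only one cylinder.

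Two distinct cylinders form a proper pair. Indeed, suppose that their pair is recurrent.
If they meet, they have the same label, which contradicts maximality.
If they are disjoint, the first edge of the bridge between them has the label of the first cylinder, which again contradicts maximality.

There are non-amenable vertices, for otherwise $S_x$ would be one cylinder and $x$ would be amenable.
There are at least two, since $T$ is non-trivial.
Define the walls of $T_c$ to be the cylinders containing at least two non-amenable vertices, and join each of them to these vertices.
This is a malnormal measured splitting.
To map a vertex of $T$ to $T_c$, project it to the convex hull of the non-amenable vertices, and if the result is amenable, take its cylinder.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_hyp}]
Let $T$ be a measured tree with amenable edges. Discarding the largest elliptic invariant subset of $X$, we may assume that $T$ is non-trivial.
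By Theorem \ref{thm_ell}, the edge stabilizers of $J$, if any, are elliptic in $T_c$.

Let $A$ be the stabilizer of a vertex of $V_1(J)$, and suppose that it is not elliptic in $T_c$.
Over some non-null $A$-invariant subset of $X$, the tree $T_c$ is then a non-trivial measured tree for $A$, with amenable edges.
The group $A$ is hyperbolic and $\bt(A)=0$. So Lemma \ref{lem_cyl} gives a malnormal measured splitting of $A$
in which the incident edge groups of $J$ are elliptic.
By Corollary \ref{cor_split}, $A$ splits over a virtually cyclic subgroup relative to them.
Refining $J$ by this splitting contradicts rigidity.

So $A$ is elliptic in $T_c$. As $A$ is not amenable, its equivariant section takes values in $V_1(T_c)\subset V(T)$.
For the last assertion, note that $G$ splits over a two-ended subgroup exactly when $J$ is not a point.
\end{proof}

\subsection{Measure equivalence}

The passage from Theorem \ref{thm_hyp} to Theorem \ref{thm_jsj} follows the method of Furman \cite{Fur}, as used for amalgams by Kida \cite{Kida}.
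For $v\in V_1(J)$, the only finite orbit of $G_v$ on the vertices of $J$ is $\{v\}$.
So a finite $G_v$-invariant measure on $V(J)$ is concentrated at $v$.

\begin{prop}\label{prop_coupling}
Let $\Sigma$ be a coupling of $G$ with a hyperbolic group $G'$, on which $G\times G'$ acts freely, and let $J'$ be the JSJ tree of $G'$.
Then there is a Borel family of type preserving isomorphisms $\Phi(\sigma):J\to J'$ such that $\Phi((g,g')\sigma)=g'\Phi(\sigma)g\m$.
\end{prop}

\begin{proof}
The group $G'$ satisfies the same hypotheses as $G$. Let $T'$ be the measured tree for $G$ induced by $J'$.
For $v\in V_1(J)$, Theorem \ref{thm_hyp} gives a map $\phi_v:\Sigma\to V_1(J')$ which is $G_v$-invariant and $G'$-equivariant.
Choose these maps so that $\phi_{gv}(g\sigma)=\phi_v(\sigma)$. Symmetrically, we get maps $\psi_w:\Sigma\to V_1(J)$ for $w\in V_1(J')$.

The set $\{\phi_v=w\}$ is invariant under $G_v\times G'_w$. Its quotient by $G'_w$ embeds in $\Sigma/G'$, so it has finite measure.
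The map $\psi_w$ pushes this measure to a $G_v$-invariant measure on $V(J)$. Hence $\psi_w=v$ on this set.
By symmetry, $\Phi(\sigma):v\mapsto\phi_v(\sigma)$ is a bijection from $V_1(J)$ to $V_1(J')$.

Let $a'$ be a wall of $T'$, and let $v,w\in V_1(J)$ correspond to two of its neighbours.
The pairs $(a',v)$ and $(a',w)$ are images of edges of $T'$, so they are recurrent.
By Corollary \ref{cor_convex} and Lemma \ref{lem_acyclic}(1), $(a',a)$ is recurrent for every $a\in V_0(J)$ between $v$ and $w$.
So all these vertices have the label $\lambda(a')$.
But the label of $a$ is the pair of ends of its stabilizer, and it determines $a$. Thus $v$ and $w$ are at distance $2$.
By symmetry, $\Phi(\sigma)$ and its inverse preserve the relation of being at distance $2$.
The vertices of $V_0(J)$ correspond to the maximal sets of vertices of $V_1(J)$ pairwise at distance $2$,
so $\Phi(\sigma)$ extends uniquely to an isomorphism.
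\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_jsj}]
Let $\Sigma$ be a coupling of $G$ and $H$ on which $G\times H$ acts freely.
If $H$ is hyperbolic, apply Proposition \ref{prop_coupling}.
For vertices or edges $s,t$, the set $\{\sigma:\Phi(\sigma)s=t\}$ is either null or a coupling of $G_s$ and $H_t$.
So almost every $\Phi(\sigma)$ is an isomorphism of the required kind.

In general, $(\Sigma\times\Sigma)/H$ is a coupling of $G$ with itself.
We get an $H$-invariant map $\Phi:\Sigma^2\to\Aut(J)$ with $\Phi(g\sigma,g'\sigma')=g'\Phi(\sigma,\sigma')g\m$. Consider
\[
\Theta=\Phi(\sigma_1,\sigma_3)\m\,\Phi(\sigma_2,\sigma_3)\,\Phi(\sigma_1,\sigma_2).
\]
It is invariant under $H$ and under the last two copies of $G$, and the corresponding quotient of $\Sigma^3$ has finite measure.
The first copy of $G$ acts on $\Theta$ by conjugation. So for $v\in V_1(J)$ the distribution of $\Theta v$ is $G_v$-invariant.
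Hence $\Theta$ is the identity.

Fix a generic $\sigma_3$, and put $\Psi(\sigma)=\Phi(\sigma,\sigma_3)$. Then $\Phi(\sigma_1,\sigma_2)=\Psi(\sigma_2)\m\Psi(\sigma_1)$.
By $H$-invariance of $\Phi$, the automorphism $\rho(h)=\Psi(h\sigma)\Psi(\sigma)\m$ does not depend on $\sigma$.
This defines an action of $H$ on $J$, with $\Psi((g,h)\sigma)=\rho(h)\Psi(\sigma)g\m$.
As before, a non-null set $\{\sigma:\Psi(\sigma)s=t\}$ is a coupling of $G_s$ and $H_t$, and every $t$ occurs in one of them.
In particular, edge stabilizers in $H$ are amenable, while stabilizers of vertices of $V_1(J)$ are not.
So every $H$-invariant subtree contains $V_1(J)$, and the action is minimal.
\end{proof}

\section{Examples}\label{sec_ex}

The hypothesis on $\bt$ is needed in Main Theorem and in Theorems \ref{thm_hyp} and \ref{thm_jsj}.
Let $\Delta$ be a cocompact hyperbolic triangle group. By Serre's lemma, it fixes a point in every $\R$-tree on which it acts isometrically.
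A surface subgroup of finite index splits along a simple closed curve, and this induces a malnormal measured splitting of $\Delta$.

In Main Theorem, malnormality cannot simply be omitted. The group $\Delta\times\Z$ has $\bt=0$.
A subgroup of finite index splits over $\Z^2$, so $\Delta\times\Z$ has a non-trivial measured tree with amenable edges.
But in any non-trivial action on an $\R$-tree, the normal subgroup $\Delta$ fixes the minimal subtree pointwise.
We do not know whether malnormality can be weakened to acylindricity.

Finally, Theorem \ref{thm_jsj} makes the valences of $J$ into invariants of measure equivalence.
Let $A$ be a non-elementary torsion-free hyperbolic group with $\bt(A)=0$ and no cyclic splitting,
such as the fundamental group of a closed hyperbolic $3$-manifold.
Let $G_k$ be the amalgam of $k\ge2$ copies of $A$ along a maximal cyclic subgroup. It is hyperbolic by \cite{BFcomb},
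and the vertices of $V_0(J)$ have valence $k$. So the groups $G_k$ are pairwise not measure equivalent.

\appendix
\section{Labels}

The following lemma is due to Adams \cite{Ad2} and, for the last assertion, to Bowen \cite{Bowen}.
They state it for subrelations, so we include a proof for bundles.

\begin{lem}\label{lem_label}
Let $G$ be hyperbolic, and let $Y$ be an amenable recurrent bundle.
There is a largest equivariant map $\lambda$ from $Y$ to finite subsets of $\partial G$, and $\lambda(y)$ has one or two elements.
If $p:Y'\to Y$ is equivariant and $Y'$ is recurrent, then $\lambda(y')=\lambda(p(y'))$.
\end{lem}

\begin{proof}
Amenability gives an equivariant map $Y\to\Prob(\partial G)$.
Since $G$ acts properly on distinct triples of $\partial G$, a probability measure attached equivariantly to a recurrent point
is supported on at most two points. The first assertion follows by exhaustion.

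Clearly $\lambda(y')\supset\lambda(p(y'))$. Suppose that on a non-null invariant set, which we take as $Y'$,
we have $\lambda(p(y'))=\{\xi\}$ and $\lambda(y')=\{\xi,\eta\}$ with $\eta\neq\xi$.
By maximality, $\eta$ is not constant on the fibres of $p$.
So some $D\subset Y$ of finite positive measure has two sections to $Y'$ giving distinct points $\eta_1,\eta_2$.
Shrinking $D$, assume that the identity of $G$ is $R$-close to the three sides of an ideal triangle $(\xi,\eta_1,\eta_2)$.
Choose constants $R\ll K\ll K'\ll L$, each large compared with the previous one and with the hyperbolicity constant.
Shrink $D$ again so that $gD\cap D=\emptyset$ for $0<|g|\le L$.

Fix $y\in D$, and call $g\in G$ marked if $g\m y\in D$. Marked points are $L$-separated.
Each marked point $g$ is near the centre of an ideal triangle having $\xi$ as a vertex.
Its \emph{legs} are the rays from $g$ to the two other vertices.
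Each leg passes close to other marked points.
Indeed, the leg corresponds to a point of $Y'$, and the returns of this point to its section give marked points along the side of the triangle.
If there were a last one in the direction of the leg, this point of $Y'$ would be proper.

Define the \emph{parent} of a marked point $q$ as the closest other marked point which is $K$-close to a ray from $q$ to $\xi$, if there is one.
Given a marked point $g$ and one of its legs, let $q\neq g$ be the marked point closest to $g$ among those which are $K'$-close to the leg.
Rays from $q$ to $\xi$ pass $K$-close to $g$. A marked point lying $K$-close to such a ray, between $q$ and $g$,
would be $K'$-close to the leg and closer to $g$ than $q$ is. So $g$ is the parent of $q$.

Thus every marked point is the parent of at least two others.
The parent map defines a map from a subset of $D$ onto $D$, given piecewise by elements of $G$, whose fibres have at least two points.
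This gives $2\mu(D)\le\mu(D)$, a contradiction.
\end{proof}

\end{document}
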